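# Serrin's overdetermined problem on arbitrary epigraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a bounded positive solution of $-\Delta u=f(u)$ in a $C^1$ epigraph of $\mathbb R^N$, with zero Dirichlet data and constant nonzero Neumann data. Let $f$ be any locally Lipschitz function. If $N\le 8$, we prove that the epigraph is a half-space if and only if $f(\sup u)\le0$. The same holds in every dimension under a one-sided linear bound on the graph. No monotonicity of $u$ is assumed, which answers a question of Wang and Wei. For epigraphs bounded from below we remove the condition on $f(\sup u)$ when $N\le3$, and for large classes of $f$ in every dimension.

## 1. Introduction

Let $N=n+1\ge2$, $g\in C^1(\mathbb R^n)$ and $\Omega=\{x_N>g(x')\}$. Let $f$ be locally Lipschitz on $[0,\infty)$, and put $F(s)=\int_0^sf$. We study solutions $u\in C^1(\overline\Omega)\cap C^2(\Omega)$ of

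$$-\Delta u=f(u),\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla u|=\kappa\ \text{ on }\partial\Omega, \tag{1}$$

where $\kappa>0$ is a constant. If $f(0)\ge0$, the positivity of $\kappa$ is automatic by Hopf's lemma.

### Known results

Berestycki, Caffarelli and Nirenberg [BCN] asked whether $\Omega$ must be a half-space. They proved it for Lipschitz, asymptotically flat graphs and $f$ of Allen–Cahn type. Farina and Valdinoci [FV] removed asymptotic flatness for $N\le3$. The best later results known to me are these.

* Ros, Ruiz and Sicbaldi [RRS] settled the case $N=2$ for bounded solutions and every $f$.
* Wang and Wei [WW] considered a class of nondegenerate nonlinearities modelled on $u-u^3$. They proved rigidity if $N=2$, if $g$ is Lipschitz, or if $N\le8$ **and** $\partial_Nu>0$, and they excluded coercive $g$. They asked whether the monotonicity assumption can be removed.
* Del Pino, Pacard and Wei [DPW] constructed counterexamples for $N\ge9$, in particular for $f(u)=u-u^3$.
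* For the Wang–Wei class, Beuvin and Farina [BF, Theorems 2.1 and 2.4] proved rigidity in all dimensions in two cases: when $\partial_Nu>0$ and $g$ has a one-sided linear bound, and when $g$ is bounded below and its translates satisfy a compactness condition $\mathcal G$. For more general $f$, they treated Lipschitz $C^3$ epigraphs bounded below in dimension $N\le3$, under further hypotheses.

Monotonicity would follow from uniqueness for the Dirichlet problem, but uniqueness can fail on epigraphs when $N\ge3$ [J]. The recent papers [L] and [RT] concern related questions for the Allen–Cahn and Fisher–KPP equations. I have not compared their consequences for those particular nonlinearities with the results below.

### New results

Consider the following conditions.

* **(G1)** $N\le8$.
* **(G2)** $g\ge-C(1+|x'|)$ on $\mathbb R^n$, or $g\le C(1+|x'|)$ on $\mathbb R^n$.
* **(G3)** $N\ge 9$, and at least $N-8$ of the derivatives $\partial_1g,\dots,\partial_ng$ are bounded on one side.

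**Theorem 1.** *Let $u$ be a bounded solution of (1) with $f(\sup u)\le0$. If one of (G1)–(G3) holds, then $\Omega$ is a half-space and $u$ is a strictly increasing function of the distance to $\partial\Omega$.*

The condition on $f(\sup u)$ is necessary, since the conclusion implies $f(\sup u)=0$. The example of [DPW] in $\mathbb R^9$, and its products with $\mathbb R^{N-9}$, show that the number $8$ is sharp in both (G1) and (G3).

**Corollary 2.** *Suppose that $f>0$ on $(0,\mu)$, $f\le0$ on $[\mu,\infty)$, and $\liminf_{s\downarrow0}f(s)/s>0$. Under any of (G1)–(G3), the conclusion of Theorem 1 holds for every bounded solution.*

*Proof.* If $f(\sup u)>0$, then $-\Delta u\ge cu$ in $\Omega$ for some $c>0$. This is impossible, because $\Omega$ contains balls whose first Dirichlet eigenvalue is less than $c$. ∎

Corollary 2 covers all the nonlinearities of [BCN] and [WW]. For the latter class every solution is bounded [BF, Corollary 5.4]. So Corollary 2 answers the question of Wang and Wei. It also removes monotonicity from [BF, Theorem 2.1] and the condition $\mathcal G$ from [BF, Theorem 2.4].

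**Theorem 3.** *Let $u$ be a bounded solution of (1), and let $g$ be bounded below. Then $g$ is constant and $u$ is a strictly increasing function of $x_N$ in each of the following cases:*

1. *$N\le3$;*
2. *$\{s>0:f(s)>0\}$ is an interval;*
3. *$f\in C^1$, $f\ge0$ and $N\le11$;*
4. *$f\in C^1$ has only simple zeros, and $F$ takes different values at different zeros of $f$.*

Case 1 contains the bounded cases of [BF, Theorems 3.3–3.5, 4.5, 4.6], without their extra hypotheses on $f$ and $g$. Cases 2 and 4 hold in every dimension. Case 2 includes monostable, ignition and bistable nonlinearities, however degenerate, as well as $u^p$ and $u^p-u$. When no one-dimensional solution exists, the theorem is a nonexistence result.

I do not decide whether $f(\sup u)>0$ can occur in the remaining cases. I also do not treat the unbounded solutions considered in [BF] for $N\le3$.

### Method and conventions

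The proof in [WW] uses monotonicity to show that $u$ minimizes an energy. We work directly with $\partial\Omega$ and the large balls touching it.

Comparison on large balls appears in [BCN, WW]. Lemma 4 is a Modica-type estimate (compare [RSW]), proved by the two-point maximum principle (compare [AX]). The use of contact sets follows Savin [S], and working at unit resolution is in the spirit of [DS]. Condition (G3) comes from [Fa]; see also [Fe] for energy minimizers. The main new ingredients are Lemmas 6, 8 and 9, which need no nondegeneracy of $f$.

Write $\Gamma=\partial\Omega$, $K=\mathbb R^N\setminus\Omega$ and $M=\sup u$, and extend $u$ by zero to $K$. Since $\kappa>0$, we have $g\in C^2$ and $u\in C^2(\overline\Omega)$, with no uniform bounds; see [V, Theorem 1] and the end of the introduction of [BF]. We regard

$$\nu=\frac{(-\nabla g,1)}{\sqrt{1+|\nabla g|^2}}$$

as a $C^1$ vector field on $\mathbb R^N$. The letter $\Lambda$ denotes a Lipschitz constant of $f$ on the relevant bounded interval. Closed sets converge in the local Hausdorff (Kuratowski) sense. We pass to subsequences freely.

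## 2. A gradient bound and radial subsolutions

**Lemma 4.** *For every bounded solution, $W:=F(M)-F$ is positive on $[0,M)$, and $|\nabla u|^2\le2W(u)$ in $\overline\Omega$.*

*Proof.* Put $F^*=\max_{[0,M]}F$ and take $c>F^*$. For $q(t)=1$ or $q(t)=t$, solve

$$\psi''+\varepsilon q(t)\psi'+f(\psi)=0,\qquad\psi(0)=0,\quad\psi'(0)=\sqrt{2c}.$$

For $\varepsilon=0$, and hence for a small fixed $\varepsilon>0$, we have $\psi'>0$ until $\psi$ has passed $M$. So $v=\psi^{-1}(u)$ is bounded, and

$$\Delta v=\varepsilon q(v)+O\big(\big||\nabla v|^2-1\big|\big)\ \text{ in }\Omega,\qquad|\nabla v|=\kappa/\sqrt{2c}\ \text{ on }\Gamma.$$

*Step 1: $\kappa^2\le2F^*$.* Otherwise take $2c<\kappa^2$ and $q=1$. Choose $z$ with $\operatorname{dist}(z,\Omega)>n/\varepsilon$. The function $|x-z|-v(x)$ attains its minimum over $\overline\Omega$. The minimum point is not on $\Gamma$, where $\partial_\nu v>1$. At an interior minimum, $|\nabla v|=1$ and $\varepsilon=\Delta v\le n/|x-z|$. This is a contradiction.

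*Step 2.* Now $2c>\kappa^2$. Take $q(t)=t$, and suppose that $v$ is not $1$-Lipschitz on $\mathbb R^N$. Then there is $m>0$ such that, for all small $\delta>0$,

$$v(x)-v(z)-|x-z|-\delta\sqrt{1+|x|^2}$$

attains a maximum of at least $m$. At a maximum point, $v(x)-v(z)\ge m$, so $x\in\Omega$ and $x\neq z$.

Also $z\in\Omega$. Indeed, near each point of $K$ the Lipschitz constant of $v$ is less than $1$, so otherwise moving $z$ towards $x$ would increase the expression.

Thus $|\nabla v(z)|=1$ and $|\nabla v(x)|=1+O(\delta)$. Translating both points together gives $\Delta v(x)-\Delta v(z)\le N\delta$. Hence $\varepsilon m\le C\delta$, which is false for small $\delta$.

So $|\nabla v|\le1$. Since $\frac12\psi'^2+F(\psi)\le c$, letting $c\downarrow F^*$ gives $|\nabla u|^2\le2(F^*-F(u))$.

If $F(s)=F^*$ for some $s\in(0,M)$, then $|\nabla u|\le C|u-s|$. As $u$ takes the value $s$, Gronwall's lemma gives $u\equiv s$ in $\Omega$, which is impossible. Also $F(0)<F^*$ by Step 1. So $F$ attains $F^*$ only at $M$. ∎

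**From here to the end of Section 5, assume $f(M)\le0$.**

If $u(x_k)\to M$, the uniformly Lipschitz functions $u(x_k+\cdot)$ have a limit that solves the equation where it is positive. By the strong maximum principle this limit is identically $M$. Hence $f(M)=0$ and $u<M$. Moreover, for each $s<M$ we have $u>s$ on arbitrarily large balls.

Let $U'=\sqrt{2W(U)}$ with $U(0)=0$. Since $W(s)\le C(M-s)^2$, the function $U$ maps $[0,\infty)$ increasingly onto $[0,M)$. Define

$$a=U'^2,\qquad A(t)=\int_t^\infty a=\int_{U(t)}^M\sqrt{2W},\qquad b(t)=\int_0^t\frac1a,\qquad\Psi(t)=2n\int_0^t\frac Aa.$$

As $t\to\infty$ we have $b(t)\to\infty$ and $A(t)\to0$. Therefore

$$\Psi(t)=o(b(t)). \tag{2}$$

**Lemma 5.** *For all large $R$ there is a nondecreasing $V_R\in C^{1,1}([0,R])$ with $V_R(0)=0$ and the following properties. The function $v_z(x)=V_R(R-|x-z|)$ satisfies $-\Delta v_z\le f(v_z)$ in $B_R(z)$, and $u\ge v_z$ there whenever $B_R(z)\subset\Omega$. As $R\to\infty$, uniformly for bounded $t$,*

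$$V_R'(t)=U'(t)+O(1/R),\qquad U^{-1}(V_R(t))=t-\frac{\Psi(t)+o(1)}R. \tag{3}$$

*Proof.* For $\delta\in(R^{-3/2},2R^{-3/2})$ put

$$W_R(s)=W(s)-\frac{2n}R\int_s^M\sqrt{2W}-\delta.$$

Let $s_R\in(0,M)$ be its first zero, and set $T_R=\int_0^{s_R}(2W_R)^{-1/2}$. By Fubini's theorem, the average over $\delta$ of $\int_{\{W_R>0\}}(2W_R)^{-1/2}\,ds$ is at most $\sqrt2MR^{3/4}$. So we can fix $\delta$ with $T_R\le R/2$.

Let $V_R'=\sqrt{2W_R(V_R)}$ on $[0,T_R]$, and $V_R=s_R$ afterwards. Where $v_z<s_R$, we have $|x-z|\ge R/2$ and

$$\Delta v_z=W'(v_z)+\frac{2n}R\sqrt{2W(v_z)}-\frac n{|x-z|}V_R'\ge W'(v_z)=-f(v_z).$$

Where $v_z=s_R$, the inequality holds because $W'(s_R)\le W_R'(s_R)\le0$.

The set of $z$ with $\overline B_R(z)\subset\Omega$ is the epigraph of a continuous function, so it is connected. Consider the subset on which $u>v_z$ in $\overline B_R(z)$. It is open, it is nonempty because $s_R<M$, and it is relatively closed by the strong maximum principle. So it is the whole set. By continuity, $u\ge v_z$ whenever $B_R(z)\subset\Omega$.

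Finally, $\zeta=U^{-1}\circ V_R$ satisfies $\zeta(0)=0$ and

$$\zeta'^2=1-\frac{4nA(\zeta)/R+2\delta}{a(\zeta)},$$

which gives (3). ∎

Call $p\in\Gamma$ an **$R$-contact point with centre $z$** if $B_R(z)\subset\Omega$ and $p\in\partial B_R(z)$. Such points exist for every $R$, and at such a point $\kappa\ge V_R'(0)$. Together with Lemma 4, this gives $\kappa^2=2W(0)$.

Thus the nonnegative function $W(u)-\frac12|\nabla u|^2$ vanishes on $\Gamma$. Its inner normal derivative there is $\kappa(\Delta u-u_{\nu\nu})=\kappa^2\operatorname{div}\nu$. Since $\nu$ does not depend on $x_N$,

$$\operatorname{div}\nu\ge0\quad\text{in }\mathbb R^N. \tag{4}$$

## 3. Three lemmas on contact points

Fix $R_0$ large. The constants in Lemmas 6 and 7 depend only on $N$, $f$ and $M$.

**Lemma 6.** *Let $R\ge R_0$, and let $p$ be an $R$-contact point with centre $z$. Suppose that $B_R(z')\subset\Omega$ and $|z-z'|\le R$. If $|q-z'|\le|q-z|$ for some $q\in\overline B_1(p)$, then $|z-z'|\le C$.*

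*Proof.* Write $z'-z=\rho\omega$ with $\rho>0$ and $|\omega|=1$, and let $\nu=\nu(p)$. From $|z'-p|\ge R$ we get $\omega\cdot\nu\ge-\rho/(2R)\ge-\frac12$. Put $x_0=p+8(\nu+\omega)$. Then

$$B_2(x_0)\subset B^*:=B_{100}(p+100\nu)\subset B_R(z).$$

For $x\in\overline B_1(x_0)$ we have $(x-q)\cdot\omega\ge2$. Hence

$$|x-z|^2-|x-z'|^2=|q-z|^2-|q-z'|^2+2\rho\,(x-q)\cdot\omega\ge4\rho,$$

and so $|x-z|-|x-z'|\ge2\rho/R$. Also $0\le R-|x-z|\le17$, and $V_R'\ge c$ on $[0,19]$. Therefore

$$\phi:=u-v_z\ge v_{z'}-v_z\ge c\rho/R\quad\text{on }\overline B_1(x_0).$$

In $B^*$ we have $\phi\ge0$ and $\Delta\phi\le\Lambda\phi$, and $\phi(p)=0$. Compare $\phi$ with a multiple of the solution of $\Delta H=\Lambda H$ in $B^*\setminus\overline B_1(x_0)$ that equals $1$ on the inner sphere and $0$ on the outer sphere. Up to rigid motions these configurations form a compact family, so Hopf's lemma gives $\partial_\nu\phi(p)\ge c\rho/R$. But $\partial_\nu\phi(p)=\kappa-V_R'(0)\le C/R$ by (3). ∎

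**Lemma 7.** *There is $r_0\in(0,\frac14]$ such that $\mathcal H^n(\Gamma\cap B_r(p))\ge cr^n$ for all $r\le r_0$ and all $R$-contact points $p$ with $R\ge R_0$.*

*Proof.* Let $\mu(r)$ be the mean of $u$ over $\partial B_r(p)$. Lemmas 4 and 5 give $c_1r\le\mu(r)\le Cr$ for $r\le1$. Hence, for a small fixed $\lambda>0$, we have $\mu'(s)\ge c_1/2$ on a subset of $(\lambda r,r)$ of positive measure. For almost every $s$,

$$|\partial B_s|\,\mu'(s)=\kappa\,\mathcal H^n(\Gamma\cap B_s(p))-\int_{\Omega\cap B_s(p)}f(u).$$

The last integral is $O(r^{n+1})$, and the claim follows. ∎

The next lemma is a large-scale counterpart of (4), with the opposite sign.

**Lemma 8.** *Let $S$ be a symmetric $n\times n$ matrix with $\operatorname{tr}S<0$. There is $L>0$ with the following property. Let $p$ be an $R$-contact point with $R\ge L$, let $(y,t)\in\mathbb R^n\times\mathbb R$ be any orthonormal coordinates centred at $p$, and let $|m|\le1/L$. Then*

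$$K\cap B_L(p)\not\subset\Big\{t\le m\cdot y+\frac{Sy\cdot y}{2R}\Big\}.$$

*Proof.* Suppose the inclusion holds. A rotation by an angle $O(|m|)$ removes the linear term, at the cost of replacing $S$ by $S+C|m|I$; here we use $|t|\le L\le R$. After a fixed small increase of $S$, we may therefore assume $m=0$. Put $\tau=-\operatorname{tr}S>0$. The centre of the contact ball is $(0,R)$.

The function $w=U^{-1}(u)$ satisfies $\partial_tw(0)=1$ and

$$\Delta w=\frac{a'(w)}{2a(w)}\,(1-|\nabla w|^2)\quad\text{in }\Omega. \tag{5}$$

By (3) and $w\ge0$, uniformly on bounded sets as $R\to\infty$,

$$w\ge t-\frac{\frac12|y|^2+\Psi(t^+)+o(1)}R. \tag{6}$$

*The barrier.* Extend $a$ to a positive $C^1$ function slightly to the left of $0$. Put $\mathcal L=\Delta+(a'/a)(t)\,\partial_t$. For $T>0$, let $\lambda=b/b(T)$, so that $\mathcal L\lambda=0$. Define $\chi$ by $\chi(0)=0$ and

$$a(t)\chi'(t)=\frac\tau4A(0)-\frac\tau2A(t)-(n+\tau)\int_0^ta\lambda.$$

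Then $\chi'(0)<0$ and $\mathcal L\chi=\frac\tau2-(n+\tau)\lambda$.

By dominated convergence, $\int_0^Ta\lambda\to0$ as $T\to\infty$. With (2), this gives $\chi(T)=(\frac\tau4A(0)+o(1))\,b(T)$. So we can fix $T$ with $\chi(T)\ge\Psi(T)+2$.

Fix $\omega>0$ so small that the solution of $(a\zeta')'+\omega^2a\zeta=0$, $\zeta(0)=1$, $\zeta'(0)=0$ is positive on $[0,T]$. Set

$$\gamma(y,t)=\frac{\lambda(t)}2|y|^2+\frac{1-\lambda(t)}2\,Sy\cdot y+\chi(t)+\frac{\zeta(t)}n\sum_{i=1}^n\cosh(\omega y_i)-1.$$

This function has the following properties:

* $\mathcal L\gamma=-\tau/2$, $\gamma(0,0)=0$ and $\partial_t\gamma(0,0)<0$;
* $\gamma(y,0)\ge\frac12Sy\cdot y+\frac{\omega^2}{2n}|y|^2$;
* $\gamma\ge\frac12|y|^2+\Psi(t)+1$ on $\{t=T\}$, and also on $\{|y|=L_0,\ 0\le t\le T\}$ for a large fixed $L_0$.

*The comparison.* Let $\underline w=t-\gamma/R$ on

$$Q=\Big\{|y|\le L_0,\ \frac{Sy\cdot y}{2R}\le t\le T\Big\}.$$

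For $L$ large, the interior of $Q$ lies in $\Omega$. By (6), $\underline w\le w$ on the top and the side of $Q$. On the bottom, $|t|\le C|y|^2/R$, so $\gamma\ge\frac12Sy\cdot y$ and $\underline w\le0\le w$.

Suppose $w-\underline w$ has a negative minimum over $Q$. It is attained at an interior point. There $\nabla w=\nabla\underline w$, and $w=t+O(1/R)$ by (6). So (5) gives

$$0\le\Delta(w-\underline w)=\frac{\mathcal L\gamma+o(1)}R<0,$$

a contradiction. Thus $w\ge\underline w$ in $Q$, with equality at the origin. This forces $1=\partial_tw(0)\ge1-\partial_t\gamma(0,0)/R>1$, which is absurd. ∎

## 4. Blow-down limits minimize perimeter

For $s\ge0$ put $K_s=K-se_N\subset K$ and $\Gamma_s=\partial K_s$. Integrate (4) over $\Omega\cap B_r$ and over $(K\setminus K_s)\cap B_r$. For balls with any centre and almost every radius, this gives

$$\mathcal H^n(\Gamma\cap B_r)\le\mathcal H^n(\Omega\cap\partial B_r)\le Cr^n, \tag{7}$$

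$$\mathcal H^n(\Gamma_s\cap B_r)\le\mathcal H^n(\Gamma\cap B_r)+\mathcal H^n(K\cap\partial B_r). \tag{8}$$

**Lemma 9.** *There are $c,r_1>0$ such that, for $r\ge r_1$,*

$$|\Omega\cap B_r(x)|\ge cr^N\quad(x\in\overline\Omega),\qquad|K\cap B_r(x)|\ge cr^N\quad(x\in K).$$

*Proof.* Let $\mu(r)=|\Omega\cap B_r(x)|$. The isoperimetric inequality and (7) give $\mu^{n/N}\le C\mu'$, and the first bound follows.

Now let $x\in K$ and $R\ge R_0$. For each $z\in B_R(x)$, choose $s\ge0$ with $\operatorname{dist}(z,K_s)=R$, and a nearest point $p(z)\in K_s$. Then $p(z)\in B_{2R}(x)$ is an $R$-contact point of $\Gamma_s$.

For $q\in\mathbb R^N$, let $Z(q)$ be the set of centres of all $R$-contact points of all the surfaces $\Gamma_s$ that lie in $\overline B_1(q)$. Take two points of $Z(q)$ equidistant from $q$. Their two balls both lie above the lower of the two corresponding surfaces. By Lemma 6, applied to that translate of $u$, the two points are at distance at most $C$ or more than $R$.

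Hence $Z(q)\cap\partial B_r(q)$, which is empty unless $|r-R|\le1$, is covered by a bounded number of balls of radius $C$. It follows that $|Z(q)|\le C$.

Let $p_1,\dots,p_J$ be a maximal $1$-separated subset of $\{p(z)\}$. The sets $Z(p_i)$ cover $B_R(x)$, so $J\ge cR^N$. Integrating (8) over $r\in(\frac14,\frac12)$ and using Lemma 7 gives

$$c\le\mathcal H^n(\Gamma\cap B_{1/2}(p_i))+4|K\cap B_{1/2}(p_i)|.$$

Summing over $i$ and using (7), we get $cR^N\le CR^n+4|K\cap B_{3R}(x)|$. This proves the second bound. ∎

Assume from now on that $0\in\Gamma$, and let $R_k\to\infty$. By (7), the sets $K^k=K/R_k$ converge in $L^1_{\rm loc}$ along a subsequence. They also converge as closed sets, to some $E$. By Lemma 9 and the Lebesgue density theorem, the two limits agree almost everywhere. Both $E$ and its complement have measure at least $cr^N$ in $B_r(0)$, for every $r>0$.

**Proposition 10.** *The set $E$ locally minimizes perimeter.*

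*Proof.* Call a set *outward* (respectively *inward*) minimizing if adding (respectively removing) a bounded set cannot lower its perimeter $P$. We use the inequality

$$P(X\cup Y)+P(X\cap Y)\le P(X)+P(Y).$$

It shows that a set with both properties is minimizing.

Each property passes to $L^1_{\rm loc}$ limits. For example, let $E_k\to E$ be inward minimizing, and let $X\subset E$ be a competitor. Cutting and pasting on a suitable ball gives $P(E_k)\le P(E_k\cap X)+o(1)$ in that ball. Hence $P(E_k\cup X)\le P(X)+o(1)$, and $P(E)\le P(X)$ by lower semicontinuity.

By (4) and the divergence theorem, $K$ is outward minimizing, and so is $E$. For almost every $\delta>0$, the open set $E^\delta=\{\operatorname{dist}(\cdot,E)<\delta\}$ has locally finite perimeter. It suffices to prove that these sets are inward minimizing.

Suppose that one is not. Then, for some $r$ and some small $\varepsilon>0$, a minimizer $G$ of

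$$P(E^\delta\setminus G;B_{2r})+\varepsilon|G|\qquad\text{among }G\subset E^\delta\cap B_r$$

has positive measure. Let $\Sigma$ be the support of the measure $1_G\,dx$. Fix $\delta'$ with $\operatorname{dist}(\Sigma,E)<\delta'<\delta$.

For large $k$, choose $s_k\ge0$ with $\operatorname{dist}(\Sigma,K^k-s_ke_N)=\delta'$. The sets $K^k-s_ke_N$ converge to a closed set $E'\subset E$. Choose $q\in\Sigma$ and $q'\in E'$ with

$$|q-q'|=\operatorname{dist}(\Sigma,E')=\delta'.$$

Since $q\in E^\delta$, near $q$ the functional is $P(G)+\varepsilon|G|$. If $|q|=r$, intersecting $G$ with $\{x\cdot q<r^2-\eta\}$ for small $\eta>0$ would lower the volume without raising the perimeter. So $q\in B_r$, and $G$ is an unconstrained minimizer near $q$.

The set $\Sigma$ misses $B_{\delta'}(q')$. So a tangent cone of $G$ at $q$ lies in a half-space, and is therefore a half-space. By De Giorgi's regularity theorem [M, Part III], in suitable coordinates centred at $q$ we have $\Sigma=\{t\ge\varphi(y)\}$ locally, with $\varphi$ smooth and

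$$\varphi(0)=0,\qquad\nabla\varphi(0)=0,\qquad\Delta\varphi(0)=-\varepsilon.$$

Translate these coordinates to $q'$. Since $|q-q'|$ realizes the distance, $E'\subset\{t\le\varphi(y)\}$ near $q'$.

Put $S=D^2\varphi(0)+\frac\varepsilon{2n}I$, so that $\operatorname{tr}S<0$. The function $t-\frac12Sy\cdot y$ has a strict local maximum on $E'$ at $q'$. Its maximum on $K^k-s_ke_N$, in a fixed small neighbourhood of $q'$, is therefore attained at points $p_k\to q'$. A ball of fixed radius $\rho$, tangent at $p_k$ to the level set through $p_k$, lies outside $K^k-s_ke_N$.

Undoing the translation and the scaling, we obtain $\rho R_k$-contact points of $\Gamma$ that violate Lemma 8, with matrix $\rho S$ and $m\to0$. ∎

Define the nondecreasing function

$$\theta(r)=\min_{|e|=1}\ \max\Big\{\sup_{K\cap B_r}x\cdot e,\ \sup_{\Omega\cap B_r}(-x\cdot e)\Big\}\ge0.$$

**Corollary 11.** *Under any of (G1)–(G3), $\theta(r)=o(r)$ as $r\to\infty$.*

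*Proof.* We use three classical facts about nontrivial perimeter minimizers.

* Such a set has a nontrivial minimizing tangent cone at infinity. If the cone is a half-space, so is the set [G, Chapter 17].
* Nontrivial minimizing cones in $\mathbb R^d$, $d\le7$, are half-spaces [G, Chapter 10].
* If a nontrivial minimizing cone $\mathcal C$ satisfies $\mathcal C+v\subset\mathcal C$, then it is a half-space or is invariant under all translations parallel to $v$ [GMM, Lemma 2.3], [Fa, Proposition 2.1].

Let $\mathcal C$ be a tangent cone of $E$ at infinity, and suppose it is not a half-space. Since $K-se_N\subset K$ for $s\ge0$, the cone is a vertical cylinder.

Under (G1) this contradicts the second fact. Under (G2), $\mathcal C$ or its complement contains an open cone around a vertical half-axis, so the cylinder is trivial. Under (G3), each one-sided bound on $\partial_ig$ gives $K-s(\pm e_i+Ce_N)\subset K$ for all $s\ge0$ and one choice of sign. So $\mathcal C$ splits off $\mathbb R^{N-7}$, again contradicting the second fact.

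Thus every blow-down limit $E$ is a half-space. By Lemma 9, its boundary contains $0$ and $\theta(R_k)/R_k\to0$. ∎

## 5. Asymptotic flatness implies flatness

**Proposition 12.** *If $\theta(r)=o(r)$, then $\Omega$ is a half-space.*

*Proof.* Otherwise $\theta(r)\ge\theta_0>0$ for large $r$. Choose $l_k\ge k$ with

$$\frac{\theta(l_k)}{l_k}\ge\frac12\sup_{r\ge k}\frac{\theta(r)}r.$$

Dropping the index, write $l=l_k$, $\theta=\theta(l_k)$ and $\varepsilon=\theta/l\to0$. Let $e$ be an optimal direction at radius $l$. Use orthonormal coordinates $x=(y,t)$ with $t=x\cdot e$, and rescaled coordinates $Y=y/l$, $T=t/\theta$.

We have $\theta(r)\le2\varepsilon r$ for $r\ge l$. So optimal directions at radii $2^jl$ and $2^{j+1}l$ differ by at most $C\varepsilon$. Summing over $j$ gives

$$T\le C(1+|x|/l)^{3/2}\ \text{ on }K,\qquad T\ge-C(1+|x|/l)^{3/2}\ \text{ on }\overline\Omega. \tag{9}$$

Thus, in each cylinder $\mathcal Q_\rho=\{|y|<\rho l,\ |t|<l\}$, the surface $\Gamma$ lies in a slab $|T|\le C_\rho$, with $\Omega$ above the slab and $K$ below it.

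The rescaled surfaces converge to a closed set $\Gamma_\infty\subset\{|T|\le C(1+|Y|)^{3/2}\}$ that meets every line $\{Y=\text{const}\}$. Let $h^+(Y)$ and $h^-(Y)$ be the largest and smallest heights of $\Gamma_\infty$ over $Y$. They are upper and lower semicontinuous, respectively. We show that they coincide and are harmonic.

**Step 1: $h^-$ is superharmonic and $h^+$ is subharmonic.**

Where $\Gamma$ is locally a graph $T=\phi(Y)$ with $\Omega$ above it, (4) reads

$$\Delta\phi-\frac{\varepsilon^2D^2\phi(\nabla\phi,\nabla\phi)}{1+\varepsilon^2|\nabla\phi|^2}\le0. \tag{10}$$

Let $\pi$ be a quadratic polynomial, and suppose $h^--\pi$ has a strict local minimum at $Y_0$. For small $\delta$, minimize $T-\pi(Y)$ over $\overline\Omega\cap\{|Y-Y_0|\le\delta,\ |t|\le l\}$. The minimum points lie on $\Gamma$ and converge to $(Y_0,h^-(Y_0))$. At these points $\nabla\phi=\nabla\pi$ and $D^2\phi\ge D^2\pi$. So (10) gives $\Delta\pi\le0$ in the limit.

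Now suppose $h^+-\pi$ has a strict local maximum at $Y_0$, with $\Delta\pi<0$. Maximizing over $K$ in the same way gives $p\in\Gamma$ with $(Y_p,T_p)\to(Y_0,h^+(Y_0))$. Put

$$\ell(x)=T-T_p-\nabla\pi(Y_p)\cdot(Y-Y_p).$$

On $K\cap B_{\delta l/2}(p)$ we have $\ell\le\frac12D^2\pi(Y-Y_p,Y-Y_p)$. Together with (9), this gives

$$\ell(x)\le\frac\alpha2\,\frac{|x-p|^2}{l^2}\quad\text{on all of }K,$$

with $\alpha$ independent of $k$. Since $|\nabla\ell|\ge1/\theta$, the point $p$ is an $R$-contact point for $R=l^2/(\alpha\theta)\to\infty$. This contradicts Lemma 8 with $S=D^2\pi/\alpha$ and $m=\varepsilon\nabla\pi(Y_p)$.

The viscosity and classical notions of sub- and superharmonicity agree, so Step 1 is proved.

**Step 2: most of $\Gamma$ lies on a single graph, and these graphs converge.**

Fix $\rho\geq1$. Take a smooth $\varphi(y)$ with $|\varphi|\le C\theta$ and $|\nabla\varphi|\le C\varepsilon$. Choose it so that its graph is above the slab of $\mathcal Q_{2\rho}$ for $|y|\le\rho l$, below that slab near $|y|=2\rho l$, and transversal to $\Gamma$.

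Integrate $\operatorname{div}(\nu-e)\ge0$ over $\Omega\cap\{t<\varphi\}\cap\mathcal Q_{2\rho}$. The outward flux density is $-(1-\nu\cdot e)$ on $\Gamma$, and at most $\frac12|\nabla\varphi|^2$ on the graph of $\varphi$. Hence

$$\mathcal E:=\int_{\Gamma\cap\mathcal Q_\rho}(1-\nu\cdot e)\le C_\rho\,\varepsilon^2l^n.$$

Define

$$h_k(Y)=\theta^{-1}\big(|\{t\in(-l,l):(lY,t)\in K\}|-l\big).$$

These functions are locally uniformly bounded. By the Cauchy–Schwarz inequality and (7),

$$|Dh_k|(\{|Y|<\rho\})\le\theta^{-1}l^{1-n}\int_{\Gamma\cap\mathcal Q_\rho}|\nu-e|\le C_\rho.$$

So a subsequence converges almost everywhere in $\mathbb R^n$ to a function $h$.

Let $j(y)\ge1$ be the number of points of $\Gamma\cap\mathcal Q_\rho$ over $y$. By the divergence theorem, $\int_{\Gamma\cap\mathcal Q_\rho}\nu\cdot e$ is the measure of the base of $\mathcal Q_\rho$. The area formula then gives $\int(j-1)\,dy\le\mathcal E$, and so $\int_{\{j\ge2\}}j\,dy\le2\mathcal E$.

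Where $j(lY)=1$, the unique point is $(lY,\theta h_k(Y))$. For any Borel set $\Sigma\subset\Gamma\cap\mathcal Q_\rho$, it follows that

$$\mathcal H^n(\Sigma)\le\int_\Sigma|\nu\cdot e|+\mathcal E\le l^n\,|\{Y:(lY,\theta h_k(Y))\in\Sigma\}|+3\mathcal E.$$

Considering the points $Y$ that belong to infinitely many such sets, we obtain:

> **(∗)** Suppose $\Sigma_k\subset\Gamma\cap\mathcal Q_\rho$ satisfy $\mathcal H^n(\Sigma_k)\ge\beta l^n$, and their rescaled images accumulate only on a closed set $X$. Then $|\{Y:(Y,h(Y))\in X\}|\ge\beta$.

**Step 3: $h^-=h=h^+$ almost everywhere.**

Let $D\subset\mathbb R^n$ be any open ball, and let $D'$ be the concentric closed ball of half the radius. Let $X^\pm$ be the set of points at which $\pm T-\frac\alpha2|Y-\xi|^2$ attains its maximum over $\Gamma_\infty$, for some $\xi\in D'$. Since $\Gamma_\infty$ has subquadratic growth, we can fix $\alpha$ so large that $X^\pm$ is a compact subset of the graph of $h^\pm$ over $D$. Below, the constants $c$ and $c_\eta$ do not depend on $D$ or $\alpha$.

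*From below.* Let $\Sigma_k\subset\Gamma$ consist of all minimum points of $T+\frac\alpha2|Y-\xi|^2$ over $\overline\Omega\cap\{Y\in\overline D,\ |t|\le l\}$, as $\xi$ ranges over $D'$. After rescaling, these sets accumulate only on $X^-$.

At their points, for large $k$, we have $\xi=Y+\nabla\phi/\alpha$ and $D^2\phi\ge-\alpha I$. By (10), also $D^2\phi\le C(n)\alpha I$. So the map $Y+\nabla\phi/\alpha$ sends $\Sigma_k$ onto $D'$, with Jacobian at most $C(n)$ with respect to $Y$. The area formula gives $\mathcal H^n(\Sigma_k)\ge c|D|l^n$. By (∗),

$$|D\cap\{h=h^-\}|\ge c|D|.$$

*From above.* Put $R=l^2/(\alpha\theta)$. The ball of radius $R$ with lowest point $x_*=(l\xi,\theta s)$ is

$$\Big\{T>s+\frac\alpha2\,\frac{|x-x_*|^2}{l^2}\Big\}.$$

By (9), there is $s_1$ such that the following holds for all $\xi\in D'$ and all large $k$. The closed ball misses $K$ when $s=s_1$ and meets $K$ when $s=-s_1$. For $|s|\le s_1$, it can meet $K$ only where $|x|/l$ and $|T|$ are bounded independently of $k$.

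Lower the ball from $s=s_1$ until it first touches $K$, at an $R$-contact point $p(\xi)$. On bounded sets in the variables $(Y,T)$, the balls converge to the regions $\{T>s+\frac\alpha2|Y-\xi|^2\}$. So the rescaled contact points accumulate only on $X^+$.

All the centres are within distance $O(l)=o(R)$ of each other. By Lemma 6 with $q=p(\xi')$,

$$|p(\xi)-p(\xi')|\le1\quad\Longrightarrow\quad l\,|\xi-\xi'|\le C.$$

A maximal $1$-separated family $\{p_i\}$ of these contact points therefore has at least $c|D|l^n$ members.

Fix $\eta>0$, put $r=\min(r_0,\eta\theta_0)$, and let $\Sigma_k=\Gamma\cap\bigcup_iB_r(p_i)$. By Lemma 7, $\mathcal H^n(\Sigma_k)\ge c_\eta|D|l^n$. Since $\theta\ge\theta_0$, the rescaled sets accumulate only on $X^++(\{0\}\times[-\eta,\eta])$. By (∗),

$$|D\cap\{|h-h^+|\le\eta\}|\ge c_\eta|D|.$$

Both estimates hold for every ball $D$. By the Lebesgue density theorem, $h=h^-$ and $|h-h^+|\le\eta$ almost everywhere. Since $\eta$ is arbitrary, Step 3 follows.

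**Step 4: conclusion.**

Subharmonic and superharmonic functions equal the limits of their ball averages at every point. So $h^+=h^-$ everywhere, and this function is harmonic. It is $O(|Y|^{3/2})$ at infinity, and it vanishes at $0$ because $0\in\Gamma$. Hence it equals $m\cdot Y$ for some $m\in\mathbb R^n$.

Consequently $\Gamma\cap\mathcal Q_1\subset\{|t-\varepsilon m\cdot y|\le o(\theta)\}$, with $\Omega$ above this slab and $K$ below it. This gives $\theta(l_k)=o(\theta(l_k))$, a contradiction. ∎

**Proof of Theorem 1.** By Corollary 11 and Proposition 12, $\Omega$ is a half-space. Let $d$ be the distance to $\Gamma$. Lemma 4 gives $u\le U(d)$ in $\Omega$, and Lemma 5 with $R\to\infty$ gives $u\ge U(d)$. ∎

## 6. Epigraphs bounded from below

We no longer assume $f(M)\le0$. The next result extends [BF, Theorem 4.2], which requires $\nabla g$ to be bounded and globally Hölder continuous.

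**Proposition 13.** *Let $g$ be bounded below, and let $u$ solve (1) with $\nabla u$ bounded on $\Omega\cap\{x_N<\lambda\}$ for every $\lambda$. Then $\partial_Nu>0$ in $\Omega$.*

*Proof.* Assume $g\ge0$. Then $u$ is bounded and Lipschitz on each half-space $\{x_N<\lambda\}$. Put

$$u_\lambda(x)=u(x',2\lambda-x_N),\qquad D_\lambda=\{x_N<\lambda,\ u>u_\lambda\}.$$

Let $\lambda^*\ge0$ be the supremum of those $\lambda$ for which $D_\mu=\emptyset$ for all $\mu\le\lambda$. Suppose $\lambda^*<\infty$. In $H=\{x_N<\lambda^*\}$, the function $u$ is nondecreasing in $x_N$ and $u\le u_{\lambda^*}$.

*Nondegeneracy* (compare [AC]). We claim that, for $r$ below a fixed constant,

$$\sup_{B_r(x)}u\ge cr\qquad\text{if }x\in\Omega\text{ and }B_r(x)\subset H. \tag{11}$$

Choose $z$ vertically below $x$ with $\operatorname{dist}(z,\Omega)=r/2$, and let

$$\Phi=c_1r\big(e^{-N}-e^{-4N|\cdot-z|^2/r^2}\big).$$

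Take first $c_1$ and then $r$ small. On $\overline\Omega\cap\overline B_r(z)$ we then have $|\nabla\Phi|<\kappa$ and $\Delta\Phi\le-c/r<\Delta u$. So the maximum of $u-\Phi$ over this set, which is nonnegative, is attained on $\partial B_r(z)$. There $\Phi\ge cr$, and (11) follows from monotonicity in $H$.

*Compactness.* Take $\lambda_k\downarrow\lambda^*$ with $D_{\lambda_k}\ne\emptyset$. The bounded continuous function $\phi_k=(u-u_{\lambda_k})1_{D_{\lambda_k}}$ satisfies $\Delta\phi_k\ge-\Lambda\sup\phi_k$ in $\mathbb R^N$. Choose $x_k$ with $\phi_k(x_k)\ge\frac34\sup\phi_k$. For a small fixed $r$, the mean value inequality gives

$$|D_{\lambda_k}\cap B_r(x_k)|\ge\tfrac12|B_r|.$$

Translate horizontally so that $x_k'=0$, and call the translated domains $\Omega_k$. The translates of $u$ converge to a locally Lipschitz function $v$. It solves the equation where it is positive, and $v\le v_{\lambda^*}$ in $H$.

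The points of $H$ lying in infinitely many of the translated sets $D_{\lambda_k}$ form a set of positive measure. By (11) and the Lipschitz bound, $\{v>0\}$ has positive lower density at each of them. So one of them, say $x$, has $v(x)>0$. At this point $v(x)=v_{\lambda^*}(x)$.

By the strong maximum principle, $v=v_{\lambda^*}$ on the vertical segment from $x$ down to the first zero $p$ of $v$. So $v$ vanishes at the mirror image $p^*$ of $p$.

The point $p^*$ lies vertically above $x$, so a fixed neighbourhood of $p^*$ is contained in $\Omega_k$ for large $k$. Hence $v$ is $C^1$ near $p^*$, and $\nabla v(p^*)=0$ because $v\ge0$. Therefore $v\le v_{\lambda^*}=o(|\cdot-p|)$ near $p$. Since $p$ is a limit of points where $v>0$, this contradicts (11).

Thus $\lambda^*=\infty$ and $\partial_Nu\ge0$. The strong maximum principle gives $\partial_Nu>0$. ∎

**Proof of Theorem 3.** By Theorem 1, it suffices to exclude $f(M)>0$, since an affine function bounded below is constant. So suppose $f(M)>0$.

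By Lemma 4 and Proposition 13, $\partial_Nu>0$. Hence $\bar u(x')=\lim_{t\to\infty}u(x',t)$ solves $-\Delta\bar u=f(\bar u)$ in $\mathbb R^n$, and $\sup\bar u=M$.

Let $\mathcal S$ be the class of solutions $v:\mathbb R^n\to[0,M]$ for which there is a function $q$, with $|q|\le\Lambda$, such that

$$(\Delta+q)\,\partial_iv=0\quad(1\le i\le n),\qquad\int|\nabla\phi|^2\ge\int q\phi^2\quad(\phi\in C_c^\infty).$$

This class is translation invariant and compact in $C^2_{\rm loc}$.

We check that $\bar u\in\mathcal S$. Since $\partial_Nu>0$, the function $f'(u)$ is defined almost everywhere, and the analogous properties hold for $u$ in $\Omega$ with potential $f'(u)$. Take $\eta_k\in C_c^\infty(k,2k)$ with $\int\eta_k^2=1$ and $\int\eta_k'^2\to0$. Then any local weak-$*$ limit $q$ of $\int f'(u(x',t))\,\eta_k(t)^2\,dt$ works for $\bar u$. If $f\in C^1$, then $q=f'(\bar u)$, so $\bar u$ is stable in the usual sense.

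*Cases 3 and 4.* Bounded stable solutions in $\mathbb R^n$ are constant if $f\ge0$ and $n\le10$ [DF, Theorem 1]. They are also constant, for every $n$, if $f\in C^1$ has finitely many zeros, all simple, at which $F$ takes distinct values. This is a special case of the main theorem of [LWWW]; to apply it, extend $f|_{[0,M]}$ to $\mathbb R$ without new zeros. In both cases $\bar u\equiv M$, so $f(M)=0$, a contradiction.

For the other two cases we use the Sternberg–Zumbrun inequality [SZ], as in [FV, LWWW]. Testing stability with $|\nabla v|\eta$ gives, for $v\in\mathcal S$,

$$\int Q_v\,\eta^2\le\int|\nabla v|^2|\nabla\eta|^2,\qquad Q_v=|\nabla v|^2\,\Big|D\frac{\nabla v}{|\nabla v|}\Big|^2\,1_{\{\nabla v\ne0\}}. \tag{12}$$

Suppose $Q_v\equiv0$ and $v$ is not constant. By unique continuation for $\Delta+q$, the function $v$ depends on one variable. So does $q=-v'''/v'$, and the one-dimensional quadratic form is nonnegative.

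Moreover $v'$ has no zero. Indeed, the value of that form on $|v'|\eta$ is $\int v'^2\eta'^2$, which tends to $0$ for wide cutoffs $\eta$. A zero of $v'$ would be simple, and rounding the resulting corner of $|v'|$ would make the form negative.

So whenever $Q_v\equiv0$, we have $f(\sup v)=0$, and the constant $\sup v$ is a limit of translates of $v$.

*Case 1.* For $n\le2$, logarithmic cutoffs in (12) give $Q_{\bar u}\equiv0$. So $f(M)=0$, a contradiction.

*Case 2.* By (12), $\int_{B_R}Q_{\bar u}\le CR^{n-2}$. So there are balls with radii tending to infinity on which the integral of $Q_{\bar u}$ tends to zero. Translating their centres to the origin gives a limit $v\in\mathcal S$ with $Q_v\equiv0$. Hence some translates of $\bar u$ converge to a constant $m$ with $f(m)=0$.

As $f(M)>0$, we have $m<M$, and the hypothesis on $f$ gives $F\le0$ on $[0,m]$. Choose $m'\in(m,M)$ with $\max_{[0,m']}F<\kappa^2/2$. Then $u\le\bar u\le m'$ on arbitrarily wide vertical cylinders.

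Repeat Step 1 of Lemma 4 with $m'$ in place of $M$. Put $T_0=\psi^{-1}(m')$, fix $\rho>n/\varepsilon$, and take one of these cylinders with radius greater than $\rho+T_0+1$. Choose $z$ on its axis with $\operatorname{dist}(z,\Omega)=\rho$.

The minimum of $|x-z|-\psi^{-1}(u(x))$ over $\overline\Omega\cap\overline B_{\rho+T_0+1}(z)$ is at most $\rho$, so it is not attained on the bounding sphere. As in Lemma 4, it can be attained neither on $\Gamma$ nor in $\Omega$. This contradiction completes the proof. ∎
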